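# Submodular Maximization in MapReduce Takes Θ(1/√ε) Rounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study monotone submodular maximization under a cardinality constraint in the MapReduce (MPC) model. The best known $(1-1/e-\varepsilon)$-approximations take $O(1/\varepsilon)$ rounds. Liu and Vondrák asked whether this is necessary, and noted that even ratio $1-1/e$ in constantly many rounds had not been ruled out. We show that the answer is $\Theta(1/\sqrt\varepsilon)$ rounds. The algorithm builds on the dynamic threshold that Huang and Kakimura introduced for streaming. The lower bound is unconditional in the value-oracle model and allows arbitrary duplication of the data. The two bounds also match in their dependence on the memory per machine.

## 1. Introduction

Let $f:2^V\to\mathbb R_{\ge0}$ be monotone and submodular, with $f(\emptyset)=0$ and $|V|=n$. Write $f(w\mid S)=f(S\cup\{w\})-f(S)$ and $\mathrm{OPT}=\max_{|S|\le k}f(S)$.

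In the MPC model, the elements are spread over machines with $O(s)$ words of memory each. An element or a number takes $O(1)$ words. In a round, each machine computes locally and then sends and receives $O(s)$ words. A machine may query $f$ on subsets of the elements it holds. Without this restriction, one machine could run the greedy algorithm alone.

We measure memory by
$$\lambda=\frac{\log(n/k)}{\log(s/k)}.$$
The usual choice $s=\sqrt{nk}$ gives $\lambda=2$. Throughout, $\log$ is to base 2.

### Previous results

No algorithm making polynomially many queries beats $1-1/e$ by a constant [NW].

- Kumar, Moseley, Vassilvitskii and Vattani [KMVV] obtained $1-1/e-\varepsilon$ in $O(1/\varepsilon)$ times a logarithmic number of rounds.
- Barbosa, Ene, Nguyễn and Ward [BENW] obtained $O(1/\varepsilon)$ rounds, duplicating the data $O(1/\varepsilon)$ times.
- Liu and Vondrák [LV] obtained $O(1/\varepsilon)$ rounds without duplication. To my knowledge this is still the best bound.
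- Assadi and Khanna [AK] proved that a restricted class of algorithms with memory $n^\delta$ needs $\Omega(1/\delta)$ rounds for any constant ratio. This bound does not grow as $\varepsilon\to0$.

Liu and Vondrák posed the following problem:

> "The most intriguing remaining question in our opinion (for the cardinality constrained submodular problem) is whether Θ(1/ε) rounds are necessary to achieve a (1−1/e−ε)-approximation. So far there is no evidence that a (1−1/e)-approximation in a constant number of rounds is impossible."

Lower bounds growing with $1/\varepsilon$ are known in two related models. Hajiaghayi, Mittal and Monemizadeh [HMM] recently showed that streaming with memory nearly linear in $k$ takes $\Theta(1/\varepsilon)$ passes. Li, Liu and Vondrák [LLV] proved lower bounds on rounds of non-adaptive queries. Neither result applies here, because an MPC machine has much more memory and can query adaptively within a round.

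### New results

**Theorem 1 (algorithm).** Let $k\log^4n\le s\le n$ and $0<\varepsilon<1$. There is a randomized polynomial-time MPC algorithm on $O(n/s)$ machines that finds a $(1-1/e-\varepsilon)$-approximation with probability $1-O(1/n)$. It works from any initial partition of the elements, and its number of rounds is
$$O\big(\lambda\cdot\log_s n\cdot\min\{\varepsilon^{-1/2},\,k^{1/2}\}\big).$$

For $s=\sqrt{nk}$ this is $O(1/\sqrt\varepsilon)$ rounds. The total memory is $O(n)$, whatever the value of $\varepsilon$.

**Theorem 2 (lower bound).** There are absolute constants $c_*,\varepsilon_0>0$ such that the following holds. Let $0<\varepsilon\le\varepsilon_0$, and let $L,Q,k,s,n$ be positive integers with
$$s\ge k\ge \frac{L}{\varepsilon^{4}}\log\frac{QL}{\varepsilon},\qquad n\ge \frac{k}{\varepsilon^{3}}\Big(\frac{sL}{k\varepsilon^4}\Big)^{L}.$$
Then there is a distribution over monotone submodular functions on $n$ elements, all with $\mathrm{OPT}=1$, that is hard in the following sense. Consider any randomized algorithm that uses

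- at most $Q$ machines, each holding at most $s$ elements,
- at most $Q$ queries in total, and
- at most $c_*L/\sqrt\varepsilon$ rounds.

With probability at least $1-\varepsilon$, its output has value at most $1-1/e-2\varepsilon$. In particular, the expected value is below $1-1/e-\varepsilon$.

**Corollary 3.** Fix $0<\alpha<\sigma<1$, and let $k=\Theta(n^\alpha)$ and $s=\Theta(n^\sigma)$. Allow polynomially many machines and queries. There is $\xi>0$ such that, for large $n$ and $n^{-\xi}\le\varepsilon\le\varepsilon_0$, the optimal number of rounds for ratio $1-1/e-\varepsilon$ is
$$\Theta(\lambda/\sqrt\varepsilon),$$
with constants depending only on $\sigma$. Ratio $1-1/e$ itself requires $n^{\Omega(1)}$ rounds.

*Proof.* The upper bound is Theorem 1. For the lower bound, note that $\lambda$ tends to $\lambda_0=(1-\alpha)/(\sigma-\alpha)>1$. Take $L=\lceil\lambda_0\rceil-1\ge\lambda_0/2$. Then $k(s/k)^L=n^{1-\Omega(1)}$, so the hypotheses of Theorem 2 hold if $\xi$ is small. For the last claim, take $\varepsilon=n^{-\xi}$. ∎

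### Ideas and credit

Huang and Kakimura [HK] take a guess $v\le\mathrm{OPT}$ and accept elements whose marginal value reaches the *dynamic threshold*
$$\frac{(1-\varepsilon)v-f(S)}{k}.$$
Their key lemma says that a full pass either fills $S$ or gains $\varepsilon v$. This gives $O(1/\varepsilon)$ passes.

We run their rule on a sample, updating the threshold after every insertion. When the sample is exhausted, some optimal elements still exceed the threshold. Their inequality then becomes a bound on a product:
$$(\text{recent gain in value})\times(\text{fraction of the optimum above the threshold})\ \ge\ \varepsilon v .$$
The first factor has a bounded sum over all rounds. We make the same true of the second by sampling the offending elements more often. Cauchy–Schwarz then gives the square root.

Sampling and filtering come from [KMVV]. The reweighting is Clarkson's [C], with a large multiplier as in [AKZ]. Measuring progress by the part of the optimum found so far appears in [BENW].

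The lower bound hides the optimum from queries as in [NW, V], and uses a chain of penalties as in [LLV]. The exponent comes from a chain of quadratic terms, as in Nesterov's lower bound for smooth convex optimization [N].

## 2. The algorithm

Set
$$\mu=(s/k)^{1/4},\qquad \Lambda=\lceil\log_\mu(n/k)\rceil=\lceil4\lambda\rceil,\qquad \alpha_k=1-(1-1/k)^k .$$
Since $(1-1/k)^k\le e^{-1-1/(2k)}$, we have $\alpha_k\ge1-1/e+1/(9k)$.

The main subroutine takes numbers $0<u<v$, where $u$ plays the role of $(1-\varepsilon)v$. Define
$$\tau(S)=\frac{u-f(S)}{k}.$$
An element $w$ *violates* $S$ if $f(w\mid S)>\tau(S)$.

**Test$(u,v)$.** Start with $S=\emptyset$ and $p_w=k/n$ for all $w\in V$. Repeat the following $r=\big\lfloor\Lambda\big(1+\sqrt{v/(v-u)}\big)\big\rfloor+1$ times.

1. Sample each $w$ independently with probability $p_w$.
2. While some sampled element violates the current $S$, add it to $S$. As soon as $f(S)\ge\alpha_ku$, return $S$.
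3. For every $w\in V$ that violates $S$, set $p_w\leftarrow\min\{1,\mu p_w\}$.

If no set has been returned after $r$ iterations, report failure.

Let $S_j$ be the set $S$ after iteration $j$, with $S_0=\emptyset$.

**Lemma 4.** A returned set has at most $k$ elements. If $\mathrm{OPT}\ge v$, then Test$(u,v)$ returns a set, whatever the random choices.

*Proof.* Each insertion replaces $u-f(S)$ by at most $1-1/k$ times its value. So $f(S)\ge\alpha_ku$ after at most $k$ insertions.

Now suppose that $\mathrm{OPT}\ge v$ and the test fails. Then the thresholds $\tau(S_j)$ are positive and nonincreasing.

No element sampled in iteration $j$ violates $S_j$. After $\Lambda$ violations an element has $p_w=1$, so it is sampled in every later iteration. Hence **every element violates at most $\Lambda$ of the sets $S_1,\dots,S_r$**, counted by index.

Fix $j>\Lambda$ and any element $w$. There is an index $i\in\{j-\Lambda,\dots,j\}$ such that $w$ does not violate $S_i$. By submodularity,
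$$f(w\mid S_j)\le f(w\mid S_i)\le\tau(S_i)\le\tau(S_{j-\Lambda}).\tag{1}$$

Let $O$ be an optimal set. Let $\beta_jk$ be the number of its elements that violate $S_j$, and let $\Delta_j=f(S_j)-f(S_{j-\Lambda})$. Applying (1) to those elements gives
$$
\begin{aligned}
v-f(S_j)&\le\sum_{o\in O}f(o\mid S_j)\\
&\le k\tau(S_j)+\beta_jk\big(\tau(S_{j-\Lambda})-\tau(S_j)\big)\\
&=u-f(S_j)+\beta_j\Delta_j .
\end{aligned}
$$
Thus $\beta_j\Delta_j\ge v-u$ for every $j>\Lambda$.

The bound on violations gives $\sum_j\beta_j\le\Lambda$. Telescoping gives $\sum_{j>\Lambda}\Delta_j\le\Lambda f(S_r)\le\Lambda v$. By Cauchy–Schwarz,
$$(r-\Lambda)\sqrt{v-u}\le\sum_{j>\Lambda}\sqrt{\beta_j\Delta_j}\le\Lambda\sqrt v .$$
This contradicts the choice of $r$. ∎

**Lemma 5.** With probability $1-O(rn^{-4})$, every sample in the test has $O(\mu(k+r)\log n)$ elements.

*Proof.* Write $p(X)=\sum_{w\in X}p_w$. Condition on the history before iteration $j$. For each $T\subseteq V$ with $|T|\le k$, let $X(T)$ be the set of elements that violate $S_{j-1}\cup T$.

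The sample misses $X(T)$ with probability at most $e^{-p(X(T))}$, and there are at most $n^i$ sets $T$ of size $i$. So, except with probability $(k+1)n^{-5}$, the sample meets every $X(T)$ with $p(X(T))>(|T|+5)\ln n$.

If step 3 is reached, the sample misses $X(S_j\setminus S_{j-1})$. Step 3 therefore increases $p(V)$ by at most $\mu(|S_j\setminus S_{j-1}|+5)\ln n$. Summing over iterations, we have
$$p(V)\le k+\mu(k+5r)\ln n$$
throughout. A Chernoff bound for each sample finishes the proof. ∎

### Proof of Theorem 1

We achieve ratio $\alpha_k(1-\varepsilon)$. This is at least $1-1/e$ when $\varepsilon=1/(9k)$, so we may assume $\varepsilon\ge1/(9k)$. We may also assume $\mathrm{OPT}>0$.

**A rough estimate.** Compute $M=\max_wf(\{w\})$, so that $M\le\mathrm{OPT}\le kM$. Run Test$(3v/4,v)$ in parallel for $v=2^iM$, $0\le i\le\log k$. This takes $O(\Lambda)$ iterations. One guess satisfies $v\le\mathrm{OPT}<2v$. By Lemma 4, the best value $v_0$ found satisfies $v_0\le\mathrm{OPT}\le5v_0$.

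**Refinement.** Maintain an interval $[a,b]$ such that $\mathrm{OPT}\le b$ and we hold a feasible set of value at least $\alpha_ka$. Start with $[v_0,5v_0]$.

While $D=b-a$ exceeds $\varepsilon v_0$, run Test$(u,v)$ with $u=a+D/3$ and $v=a+2D/3$. On success set $a=u$, and on failure set $b=v$. Lemma 4 shows that the invariant is preserved. At the end, $a\ge(1-\varepsilon)\mathrm{OPT}$.

Each test takes $O(\Lambda\sqrt{v_0/D})$ iterations and multiplies $D$ by $2/3$. These costs form a geometric series with sum $O(\Lambda/\sqrt\varepsilon)$.

**Implementation.** In an iteration, every machine samples its own elements and sends the sample to machine 1. That machine performs step 2 and broadcasts $S$. Every machine keeps the chain $S_1\subseteq S_2\subseteq\cdots$, using $O(k+r)$ words per test, and recomputes each $p_w$ from it.

Every test has $r=O(\sqrt k\log n)$, and $O(\log n)$ tests run at once. By Lemma 5, with probability $1-O(1/n)$, the samples in each iteration have total size $O(\mu k\log^3n)=O(s)$.

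Taking a maximum and broadcasting $O(s)$ words are standard operations that cost $O(\log_sn)$ rounds. For the broadcast, give each word its own tree of fan-out $s$ and spread the tree nodes evenly over the machines. So each iteration costs $O(\log_sn)$ rounds. ∎

**Remark.** An iteration can also be carried out in one pass over a stream in any order. This gives a streaming algorithm with $O(s)$ memory and $O(\lambda/\sqrt\varepsilon)$ passes. It is consistent with [HMM], whose hard instances let $\lambda$ grow with $1/\varepsilon$.

## 3. The lower bound

The instance has $g=\Theta(1/\sqrt\varepsilon)$ groups arranged in a path. Each group has a class of special elements. A solution pays a quadratic penalty when neighbouring groups contribute different amounts of special elements.

All elements of the first group are special. In later groups special elements are rare. They can be recognized only by a machine that holds many special elements from an adjacent group, and isolating them then takes $L$ rounds.

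An algorithm that has not finished the last group must let the special amount fall from about 1 to about 0 along the path. The average penalty is then $\Omega(1/g^2)$.

All constants in this section, including those in $O(\cdot)$, are absolute.

### 3.1 A function on two groups

Fix two smooth functions on $\mathbb R$:

- a nondecreasing $\chi$ with $\chi=0$ on $(-\infty,2]$ and $\chi=1$ on $[3,\infty)$;
- a convex $\varphi$ with $\varphi=0$ on $(-\infty,1]$, $\varphi''\ge1$ on $[2,3]$, and $0\le\varphi'\le2$.

For small $\eta>0$, put $\theta=\eta^3$ and
$$\psi(d)=\ln\cosh d,\qquad\psi_\theta(d)=\chi(|d|/\theta)\,\psi(d).$$
The function $\psi$ is even and convex, and its first three derivatives are bounded. It satisfies $d^2/4\le\psi(d)\le d^2/2$ for $|d|\le1$, and $|\psi'(d)|\le|d|$. Hence $\psi_\theta(d)=0$ for $|d|\le2\theta$, and
$$0\le\psi-\psi_\theta\le5\theta^2,\qquad|\psi'-\psi_\theta'|=O(\theta),\qquad|\psi_\theta''|=O(1).\tag{2}$$

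Consider points $x=(a,b,z,a',b',z')$ in $\Omega=(\mathbb R_{\ge0}^2\times[0,1])^2$. Call the coordinates $z,z'$ *hidden* and the other four *visible*. Define
$$t=\frac{a+b+z+a'+b'+z'}2,\qquad h=\frac{z+z'}2,\qquad d=(b+z)-(b'+z').$$

**Lemma 6.** There are constants $c\in(0,1]$ and $C>0$ such that, for every sufficiently small $\eta$, some smooth $G:\Omega\to\mathbb R$ has these properties.

1. All first partial derivatives of $G$ are nonnegative. All second partial derivatives, pure and mixed, are nonpositive.
2. $G(0)=0$ and $G(0,0,1,0,0,1)\ge1$.
3. If $h\le\eta$, then $G(x)=1-e^{-t+c\psi_\theta(d)}+2C\eta t$.

*Proof.* Let
$$R=e^{-t+c\psi(d)},\qquad R_\theta=e^{-t+c\psi_\theta(d)}.$$
For a coordinate $p$, write $D_p=2\,\partial/\partial p$. Then $D_pt=1$ and $|D_pd|\le2$. Also $D_ph=\iota_p$, where $\iota_p$ is 1 for hidden $p$ and 0 for visible $p$.

For $j\le3$, the ratio $(-1)^jD_{p_1}\cdots D_{p_j}R/R$ is a polynomial in $c\psi',c\psi'',c\psi'''$ with bounded coefficients and constant term 1. So we can fix $c$ small enough that
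$$\tfrac12R\le(-1)^jD_{p_1}\cdots D_{p_j}R\le2R\qquad(j=1,2,3).\tag{3}$$
By (2), we can also ensure that $R_\theta$ satisfies (3) for $j=1,2$, with $c$ independent of $\eta$. Since $R(0)=1$, (3) gives $R\le1$ on $\Omega$.

*Step 1: linearize in the hidden coordinates.* Let $\bar x$ be $x$ with $z$ and $z'$ set to zero, and define
$$\hat R(x)=R(\bar x)+z\,\partial_zR(\bar x)+z'\,\partial_{z'}R(\bar x).$$
Raising $z$ and $z'$ together leaves $d$ fixed, so $\partial_zR+\partial_{z'}R=-R$. Therefore
$$\hat R(x)=(1-z)\big(-\partial_zR(\bar x)\big)+(1-z')\big(-\partial_{z'}R(\bar x)\big).$$
By this formula and (3), the first partials of $\hat R$ are nonpositive on $\Omega$ and its second partials are nonnegative. Also $\hat R=0$ when $z=z'=1$.

*Step 2: compare $\hat R$ with $R_\theta$.* Let $W=\hat R-R_\theta$. We claim that on the strip $2\eta\le h\le3\eta$,
$$-O(\eta^2)\le W\le0,\qquad D_pW\ge0\ \ (p\text{ visible}),\qquad|D_pW|=O(\eta)\ \ (p\text{ hidden}).\tag{4}$$

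Let $\rho=R(\bar x)\le1$. Differentiation along the segment from $\bar x$ to $x$ is the operator $(zD_z+z'D_{z'})/2$, whose coefficients sum to $h$. By (3), on this segment $R$ lies in $[e^{-2h}\rho,\rho]\subseteq[\rho/2,\rho]$. Taylor's theorem and (3) give
$$h^2\rho/8\le R(x)-\hat R(x)\le h^2\rho .$$

For visible $p$, the function $D_p\hat R$ is the first-order Taylor polynomial of $D_pR$ in the hidden coordinates. The case $j=3$ of (3) therefore gives
$$D_p\hat R(x)-D_pR(x)\ge h^2\rho/8 .$$
For hidden $p$, we have $D_p\hat R(x)=D_pR(\bar x)$, so
$$|D_p\hat R(x)-D_pR(x)|\le2h\rho .$$

By (2), replacing $R(x)$ by $R_\theta(x)$ changes each of these three differences by $O(\theta\rho)=O(\eta^3\rho)$. Since $2\eta\le h\le3\eta$, claim (4) follows for small $\eta$.

*Step 3: interpolate.* Define
$$\tilde R=R_\theta+\chi(h/\eta)\,W+C\eta^2\varphi(h/\eta),\qquad G=1-\tilde R+2C\eta t .$$
Property 3 and $G(0)=0$ are immediate. At $(0,0,1,0,0,1)$ we have $t=h=1$ and $\tilde R=C\eta^2\varphi(1/\eta)\le2C\eta$. This proves property 2.

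For property 1, evaluate $\chi$, $\varphi$ and their derivatives at $h/\eta$. Note that $\chi'$ and $\chi''$ vanish outside the strip. First,
$$D_p\tilde R=(1-\chi)D_pR_\theta+\chi D_p\hat R+\iota_p\big(\chi'W/\eta+C\eta\varphi'\big).$$
By (4) this is at most $2C\eta$, so $D_pG\ge0$. Second,
$$
\begin{aligned}
D_pD_q\tilde R={}&(1-\chi)D_pD_qR_\theta+\chi D_pD_q\hat R\\
&+\frac{\chi'}{\eta}\big(\iota_pD_qW+\iota_qD_pW\big)+\iota_p\iota_q\Big(\frac{\chi''W}{\eta^2}+C\varphi''\Big).
\end{aligned}
$$
The first line is nonnegative. The second line is nonnegative outside the strip. By (4), it is also nonnegative inside the strip unless both $p$ and $q$ are hidden.

In that last case, (4) shows that the terms involving $W$ are $O(1)$ in absolute value, while $C\varphi''\ge C$. The function $W$ does not depend on $C$, so a large constant $C$ makes the second line nonnegative. Hence $D_pD_qG\le0$. ∎

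### 3.2 The instance

Let $c_0=c/400$, and let $c_1>0$ be a small constant fixed in Lemma 9. Set
$$g=\Big\lfloor\sqrt{\tfrac{c_0}{2\varepsilon}}\Big\rfloor,\qquad\eta=\frac{c_1}{g^2},\qquad\theta=\eta^3,\qquad\gamma=\frac\theta L,$$
$$\kappa=\Big\lfloor\frac kg\Big\rfloor,\qquad K=\Big\lceil\frac{6s}{\gamma\kappa}\Big\rceil,\qquad N=\Big\lceil\frac{6k}{\eta^2}\Big\rceil .$$
Then $\gamma\kappa=\Theta(k\varepsilon^{3.5}/L)$ and $gN=O(k\varepsilon^{-2.5})$. If $\varepsilon_0$ is small enough, the hypotheses of Theorem 2 give
$$g\ge2,\qquad\gamma\kappa\ge10\log(QL/\varepsilon),\qquad\kappa\ge1/\eta,\qquad gNK^L\le n.\tag{5}$$

Fix a public partition $V=V_1\cup\dots\cup V_g$ with $|V_i|=NK^L$ for $i\ge2$ and $|V_1|\ge N$. Independently in each group, choose nested sets
$$V_i\supseteq A_{i,1}\supseteq\dots\supseteq A_{i,L}\supseteq O_i$$
as follows.

- For $i=1$, every $A_{1,\ell}$ equals $V_1$.
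- For $i\ge2$, the set $A_{i,\ell}$ is a uniformly random subset of its predecessor, of size $NK^{L-\ell}$.
- For every $i$, the set $O_i$ is a uniformly random subset of $A_{i,L}$, of size $\kappa$.

For $S\subseteq V$, define $x_i(S)=(a_i,b_i,z_i)$ by
$$a_i=\frac{|S\cap(V_i\setminus A_{i,1})|}\kappa,\qquad z_i=\frac{|S\cap O_i|}\kappa,$$
$$b_i=\frac{|S\cap(A_{i,L}\setminus O_i)|}\kappa+\sum_{\ell=1}^{L-1}\min\Big\{\gamma,\ \frac{|S\cap(A_{i,\ell}\setminus A_{i,\ell+1})|}\kappa\Big\}.$$
The special class of group $i$ is $A_{i,L}$. Each intermediate layer imitates it until the cap $\gamma$ is reached.

Put $x_0=x_1$ and $x_{g+1}=x_g$. Use weights $\omega_0=\omega_g=1/(2g)$ and $\omega_i=1/g$ for $0<i<g$, which sum to 1. Define
$$F=\sum_{i=0}^g\omega_i\,G(x_i,x_{i+1}),\qquad f(S)=\min\Big\{1,\ F(x(S))+\frac{\eta|S|}k\Big\}.$$

**Lemma 7.** The function $f$ is monotone and submodular, with $f(\emptyset)=0$ and $\mathrm{OPT}=1$. Moreover, $f(S)=1$ whenever $|S|\ge k/\eta$.

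*Proof.* By Lemma 6, $F$ has nonnegative first partials and nonpositive second partials as a function of $(x_1,\dots,x_g)$. The vector $x(S)$ is nondecreasing in $S$. Adding a given element raises a single coordinate, by an amount that is nonnegative and nonincreasing in $S$. Hence $F(x(S))$ is monotone and submodular. Adding $\eta|S|/k$ and truncating at 1 preserve both properties.

We have $F(0)=0$ and so $F\ge0$. This gives $f(\emptyset)=0$ and the claim about large sets. Finally, $\bigcup_iO_i$ has $g\kappa\le k$ elements and has value 1 by Lemma 6(2). ∎

### 3.3 What a query reveals, and what a solution is worth

List the $m=(g-1)L$ random sets $A_{i,\ell}$ with $i\ge2$ in lexicographic order of $(i,\ell)$. Call them $B_1,\dots,B_m$. A set $S$ is **$j$-sparse** if
$$|S\cap B_{j'}|\le\gamma\kappa\ \text{ for all }j'\ge j,\qquad|S\cap O_i|\le\eta\kappa\ \text{ for all }i .$$

Write
$$y_i=b_i+z_i,\qquad u_i=a_i+y_i,\qquad t_i=\frac{u_i+u_{i+1}}2,\qquad d_i=y_i-y_{i+1}.$$
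None of these quantities depends on $O_1,\dots,O_g$. For a $j$-sparse set, Lemma 6(3) gives
$$F=1-\sum_{i=0}^g\omega_i\,e^{-t_i+c\psi_\theta(d_i)}+2C\eta\sum_{i=0}^g\omega_it_i.\tag{6}$$

**Lemma 8.** For each $1\le j\le m$ there is a set function $f_j$, determined by $B_1,\dots,B_j$ alone, such that $f(S)=f_j(S)$ whenever $S$ is $j$-sparse or $|S|\ge k/\eta$.

*Proof.* Put $f_j(S)=1$ for $|S|\ge k/\eta$. Now let $B_j=A_{i,\ell}$, and let $S$ be $j$-sparse.

- For groups $i'<i$, the values $u_{i'}$ and $y_{i'}$ are determined by $B_1,\dots,B_j$.
- In group $i$, no cap inside $A_{i,\ell}$ is exceeded. Hence
$$y_i=\frac{|S\cap A_{i,\ell}|}\kappa+\sum_{\ell'<\ell}\min\Big\{\gamma,\frac{|S\cap(A_{i,\ell'}\setminus A_{i,\ell'+1})|}\kappa\Big\}\le L\gamma=\theta.\tag{7}$$
So $y_i$ and $u_i$ are also determined by $B_1,\dots,B_j$.
- In groups $i'>i$, no cap is exceeded. Hence $u_{i'}=|S\cap V_{i'}|/\kappa$ and $y_{i'}\le\gamma$.

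It follows that $|d_{i'}|\le\theta$, and thus $\psi_\theta(d_{i'})=0$, for all $i'\ge i$. Substituting into (6) gives a formula for $f(S)$ that uses only $S$ and $B_1,\dots,B_j$. Use this formula to define $f_j$ on all sets of size below $k/\eta$. ∎

**Lemma 9.** If the constant $c_1$ is small enough, every $m$-sparse set $S$ with $|S|\le k$ satisfies $f(S)\le1-1/e-2\varepsilon$.

*Proof.* By (5),
$$\sum_{i=0}^g\omega_it_i=\frac1g\sum_{i=1}^gu_i\le\frac k{g\kappa}\le1+\eta .$$
Let $J(w)=e^{-w}-(2-w)/e$. This function is nonnegative on $\mathbb R$, and $J(w)>1/20$ for $w\le1/2$.

Write each exponential in (6) as $(2-w)/e+J(w)$, and keep the $J$ term only for $i=0$. Since $t_0=u_1$ and $d_0=d_g=0$, using (2) we obtain
$$f(S)\le1-\frac1e-\frac{J(u_1)}{2g}-\frac c{eg}\sum_{i=1}^g\psi(d_i)+O(\eta).$$

If $u_1\le1/2$, then $J(u_1)/(2g)\ge1/(40g)$.

Suppose instead that $u_1>1/2$. We have $y_1=u_1$ because $a_1=0$, and $y_g\le\theta$ by (7). So $\sum_{i=1}^gd_i=y_1-y_g\ge1/4$. By convexity,
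$$\frac1g\sum_{i=1}^g\psi(d_i)\ge\psi\Big(\frac1{4g}\Big)\ge\frac1{64g^2}.$$

In both cases $f(S)\le1-1/e-c/(200g^2)+O(\eta)$. The constant in $O(\eta)$ does not depend on $c_1$. Choose $c_1$ so that this error is at most $c/(400g^2)$. The remaining deficit is at least $c_0/g^2\ge2\varepsilon$. ∎

### 3.4 Proof of Theorem 2

We give the algorithm extra power. At the start of each round, it may place any set of at most $s$ elements on each machine, as an arbitrary function of all earlier query answers. The machines then adaptively query subsets of their own sets. At the end, the algorithm may name any set of at most $k$ elements.

By averaging, we may fix its random bits. Choose $c_*$ so that $c_*/\sqrt\varepsilon<g-1$ for all $\varepsilon\le\varepsilon_0$. The algorithm then uses at most $m-1$ rounds.

Define the *ideal run* by answering the queries of round $j$ with $f_j$ instead of $f$. If the algorithm would exceed its resource limits on these answers, stop it and output $\emptyset$.

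We use the Chernoff bound $\Pr[X\ge a]\le2^{-a}$ for $a\ge6\,\mathbb EX$. It also holds for hypergeometric $X$ [H].

**Machines hold few elements of undiscovered sets.** In the ideal run, the sets placed on the machines in round $j$ are determined by $B_1,\dots,B_{j-1}$. Condition on these. For each $j'\ge j$, the set $B_{j'}$ is then a uniformly random fixed-size subset of a known set, with density at most $1/K$.

Its intersection with a given machine's set therefore has mean at most $s/K\le\gamma\kappa/6$. The intersection exceeds $\gamma\kappa$ with probability at most $2^{-\gamma\kappa}$.

The output is determined by $B_1,\dots,B_{m-1}$ and has at most $k\le s$ elements. So the same bound applies to its intersection with $B_m$.

**Small queries contain few optimal elements.** The whole ideal run is determined by $B_1,\dots,B_m$. Conditioned on these, $O_i$ is a uniformly random $\kappa$-subset of a set of size at least $N$.

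Consider a query of size below $k/\eta$, or the output. Its intersection with $O_i$ has mean at most $(k/\eta)\kappa/N\le\eta\kappa/6$. The intersection exceeds $\eta\kappa$ with probability at most $2^{-\eta\kappa}\le2^{-\gamma\kappa}$.

**Conclusion.** We have listed at most $Qm^2+1+(Q+1)g\le4(QL/\varepsilon)^2$ bad events. By (5), with probability at least $1-\varepsilon$ none of them occurs.

In that case, every query in round $j$ of the ideal run is $j$-sparse or has size at least $k/\eta$. By Lemma 8 and induction over the queries, the real run coincides with the ideal run. Its output is $m$-sparse, so by Lemma 9 it has value at most $1-1/e-2\varepsilon$. The bound on the expectation follows because $f\le1$. ∎

## References

- **[AK]** S. Assadi, S. Khanna. Tight bounds on the round complexity of the distributed maximum coverage problem. SODA 2018. arXiv:1801.02793.
- **[AKZ]** S. Assadi, N. Karpov, Q. Zhang. Distributed and streaming linear programming in low dimensions. PODS 2019.
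- **[BENW]** R. da Ponte Barbosa, A. Ene, H. L. Nguyễn, J. Ward. A new framework for distributed submodular maximization. FOCS 2016. arXiv:1507.03719.
- **[C]** K. L. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. *J. ACM*, 1995.
- **[H]** W. Hoeffding. Probability inequalities for sums of bounded random variables. *J. Amer. Statist. Assoc.*, 1963.
- **[HK]** C.-C. Huang, N. Kakimura. Multi-pass streaming algorithms for monotone submodular function maximization. arXiv:1802.06212, 2018.
- **[HMM]** M. Hajiaghayi, D. Mittal, M. Monemizadeh. Near-optimal streaming submodular maximization over matroids. arXiv:2612.11684, 2026.
- **[KMVV]** R. Kumar, B. Moseley, S. Vassilvitskii, A. Vattani. Fast greedy algorithms in MapReduce and streaming. *ACM Trans. Parallel Comput.*, 2015.
- **[LLV]** W. Li, P. Liu, J. Vondrák. A polynomial lower bound on adaptive complexity of submodular maximization. STOC 2020.
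- **[LV]** P. Liu, J. Vondrák. Submodular optimization in the MapReduce model. SOSA 2019. arXiv:1810.01489.
- **[N]** Y. Nesterov. *Introductory Lectures on Convex Optimization.* Kluwer, 2004.
- **[NW]** G. L. Nemhauser, L. A. Wolsey. Best algorithms for approximating the maximum of a submodular set function. *Math. Oper. Res.*, 1978.
- **[V]** J. Vondrák. Symmetry and approximability of submodular maximization problems. *SIAM J. Comput.*, 2013.
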